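\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\DeclareMathOperator{\Dax}{Dax}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\id}{id}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\rptwo}{\mathbb{RP}^2}
\newcommand{\stwostwo}{S^2\times S^2}
\newcommand{\step}[1]{\vskip 8pt\noindent\emph{Step #1.}}

\begin{document}

\title{The light bulb theorem for arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a compact connected surface be embedded in a smooth 4-manifold $M$ with a transverse sphere $G$. We give the complete obstruction to replacing a homotopy by an isotopy, when both leave a neighborhood of $G$ fixed. There is no hypothesis on genus, orientability or fundamental group. The obstruction is the homology class of the double curve in a cover of the configuration space of the surface. If the meridian of $G$ is null homotopic in $M\setminus G$, the same class also decides isotopy with $G$ free to move. In general it does not: there are homotopic discs with a common interior transverse sphere and vanishing Dax invariant that are not isotopic.
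\end{abstract}

\maketitle

\section{Introduction}

Call an embedded 2-sphere $G$ in a 4-manifold $M$ a \emph{transverse sphere} for a surface if $G$ has trivial normal bundle and the two cross in a single point. Gabai's 4-dimensional light bulb theorem \cite{Ga1} says that homotopic 2-spheres with a common transverse sphere are isotopic, provided $M$ is orientable and $\pi_1(M)$ has no element of order two. He extended it to orientable surfaces all of whose loops are null homotopic in $M\setminus G$, and asked whether that condition is needed. Both hypotheses on fundamental groups turn out to be necessary \cite{Sch1}, \cite{LWXZ}, which leaves the following.

\begin{question}\label{basic question} What is the complete obstruction to isotopy for homotopic surfaces with a common transverse sphere?\end{question}

Several cases have been settled, with $M$ and the surface orientable. Schneiderman and Teichner \cite{ST} treated spheres. Kosanovi\'c and Teichner \cite{KT2} treated discs with $G\subset\partial M$, using the Dax invariant brought into the subject by Gabai \cite{Ga2}. Schwartz \cite{Sch2} treated discs with $G$ in the interior and $\pi_1(M\setminus G)=\pi_1(M)$. Lin, Wu, Xie and Zhang \cite{LWXZ} and You \cite{Yo} treated surfaces homotopic to sections of $S^2$-bundles.

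Our invariant is defined for every compact connected surface in every smooth 4-manifold, orientable or not. For an embedding $R:\Sigma\to M$, let a point of $\Omega(R)$ be an unordered pair of distinct points of $\Sigma$ together with a homotopy class of paths in $M$ joining their images. Nearby points joined by short paths form a subspace $\Delta$. The double points of a generic homotopy $H$ from $R$ to another embedding trace out a curve in $\Omega(R)$, and so give a class
$$\Dax(H)\in A(R):=H_1(\Omega(R),\Delta;\BZ^w).$$
Here $w$ is an orientation character; see \S\ref{definition section}. Apart from the correction by $\Delta$, the group $A(R)$ is the first homology of the two-strand braid group of $\Sigma$ with coefficients in $\BZ[\pi_1(M)]$. When $\Sigma$ has boundary, the values of $\Dax$ on self homotopies of $R$ form a subgroup $I(R)$.

\begin{theorem}\label{main} Let $R:S\to X$ be an embedded surface with a transverse sphere in $\partial X$. An embedding $R'$ is isotopic to $R$ if and only if $\Dax(H)=0$ for some homotopy $H$ from $R$ to $R'$. Moreover $\Dax$ is a bijection from the isotopy classes of embeddings homotopic to $R$ onto $A(R)/I(R)$.

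In particular, suppose that $R,R':\Sigma\to M$ agree near a common transverse sphere $G$ in the interior of $M$. They are isotopic by an isotopy fixing a neighborhood of $G$ pointwise if and only if they are joined by a homotopy supported away from $G$ whose Dax invariant, computed in the exterior of $G$, is zero.\end{theorem}

Next we let $G$ move. Let $N(R)\subset A(R)$ be generated by the loops in which each of the two points traverses a closed curve that preserves orientation in $\Sigma$ and is null homotopic in $M$. A \emph{lift} of $R$ is a component of the preimage of $R(\Sigma)$ in the universal cover of $M$.

\begin{theorem}\label{free} Let $R,R':\Sigma\to M$ have a common transverse sphere $G$ whose meridian is null homotopic in $M\setminus G$. Then $R$ and $R'$ are isotopic if and only if $\Dax(H)\in N(R)$ for some homotopy $H$ between them. If in addition their images coincide near $G$, then one image is carried to the other by an isotopy fixing a neighborhood of $G$ pointwise.

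Every element of $A(R)/N(R)$ is attained by some such $R'$ and $H$. If $\Sigma$ is orientable, then
$$A(R)/N(R)\cong\bigoplus H_1\bigl(\Stab\{C,C'\};\BZ^{w_1(M)}\bigr),$$
summed over the $\pi_1(M)$-orbits of unordered pairs $\{C,C'\}$ of distinct lifts of $R$.\end{theorem}

One would like to remove the condition on the meridian and conclude that $\Dax(H)=0$ always implies isotopy. For discs this is the open problem stated after Theorem 1.1 of \cite{KT2}; see also \cite[Question 3.4]{Sch2}. It is false.

\begin{theorem}\label{counterexample} There is a compact orientable 4-manifold with fundamental group $\BZ$ containing two discs that have a common transverse sphere in the interior, are joined by a homotopy $H$ with $\Dax(H)=0$, and are not isotopic. There are also such pairs of closed orientable surfaces, in other compact orientable 4-manifolds, of every genus at least two.\end{theorem}

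\begin{remark} We do not answer Question \ref{basic question} in full when $G$ may move and its meridian is essential. Theorem \ref{counterexample} shows that any answer needs more than the Dax invariant, and Theorems \ref{stable} and \ref{bundles} give what we can prove. See the questions in \S\ref{applications}.\end{remark}

We turn to applications. The trivial subgroup is malnormal, so case ii) of the first one contains Gabai's theorems for a sphere and for a connected surface of higher genus.

\begin{corollary}\label{homotopy implies isotopy} Let $R,R':\Sigma\to M$ be homotopic orientable surfaces with a common transverse sphere $G$ whose meridian is null homotopic in $M\setminus G$. They are isotopic if any one of the following holds.

i) $\pi_1(\Sigma)\to\pi_1(M)$ is onto.

ii) The image of $\pi_1(\Sigma)$ is malnormal and $\pi_1(M)$ has no element of order two.

iii) $\Sigma$ is a sphere and every element of order two in $\pi_1(M)$ reverses orientation.\end{corollary}

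\begin{theorem}\label{stable} For embeddings $R,R':\Sigma\to M$ with any common transverse sphere, the following are equivalent.

i) Some homotopy $H$ from $R$ to $R'$ has $\Dax(H)\in N(R)$.

ii) $R$ and $R'$ are isotopic in $M\#(\stwostwo)$.

iii) $R$ and $R'$ are isotopic in $M\#k(\stwostwo)$ for some $k$.\end{theorem}

The next result extends the classifications of \cite{LWXZ} and \cite{Yo} to nonorientable bases and total spaces.

\begin{theorem}\label{bundles} Let $M$ be an $S^2$-bundle over a closed aspherical surface $\Sigma$, with fiber $G$ and section $R$. Then $\Dax$ is a bijection from the isotopy classes of embeddings homotopic to $R$ with transverse sphere $G$ onto $A(R)$. This group has one cyclic summand for each nontrivial conjugacy class of $\pi_1(\Sigma)$, taken up to inversion.\end{theorem}

For nonorientable surfaces $A(R)$ contains a further kind of class, in which both points run through a crosscap. It leads to the following example.

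\begin{theorem}\label{planes} In $M=(S^1\times S^3)\#(\stwostwo)$ there are two homotopic projective planes that agree near a common transverse sphere $G$, have the same normal Euler number, carry no essential loop of $M\setminus G$, and are not isotopic.\end{theorem}

This conflicts with Theorem 2 of \cite{AS} as stated in its arXiv version, so we give a direct proof that is independent of the rest of the paper.

To prove Theorem \ref{main} we cut the surface along arcs to a disc and apply the method of \cite{KT2} to the disc. This reduction is also used in \cite{LWXZ} and by Cha and Kim \cite{CK}. As \cite{LWXZ} points out, the difficulty in a general 4-manifold is to compute the effect of moving the arcs. We avoid that computation by defining the invariant without reference to the arcs. They then stratify $\Omega(R)$, and moves of the arcs turn out to realize exactly the relations in its first homology. Recording the double curve in a space of pairs and paths is an idea of Dax \cite{Da} and Hatcher and Quinn \cite{HQ}. Here it is essential to delete the whole diagonal of $\Sigma\times\Sigma$.

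In the topological category, \cite{CK} shows that for orientable $X$ the smooth and locally flat classifications agree in the presence of a transverse sphere in $\partial X$. So Theorem \ref{main} gives both. Niu \cite{Ni} has found $\pi_1$-injective surfaces with a common transverse sphere that are homotopic but not even concordant.

\vskip 8pt
The invariant is constructed in \S2. In \S3 we realize its values and treat discs. Theorems \ref{main}, \ref{free} and \ref{counterexample} are proved in \S4, \S5 and \S6, and the applications in \S7.

\section{the Dax invariant of a homotopy}\label{definition section}

Everything is smooth. Surfaces are compact and connected, and 4-manifolds are connected. Maps of surfaces send boundary to boundary and interior to interior, and homotopies and isotopies are stationary near the boundary. A \emph{loop at} $R$ is a self homotopy of $R$. An open tubular neighborhood is denoted $\nu(\cdot)$. A transverse sphere \emph{in} $\partial X$ is an embedded sphere in $\partial X$ that crosses the boundary of the surface once. Pushing it inward gives disjoint transverse spheres in the usual sense.

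\begin{definition} For a map $f:\Sigma\to M$, let $\Omega(f)$ be the space of triples $(x,y,\gamma)$, where $x\neq y$ are interior points of $\Sigma$ and $\gamma$ is a homotopy class of paths from $f(x)$ to $f(y)$, modulo $(x,y,\gamma)\sim(y,x,\gamma^{-1})$. It is a covering space of the configuration space of unordered pairs in $\Sigma$. Let $\Delta$ consist of the triples where $x$ and $y$ are within $\epsilon$ and $\gamma$ is the image of the short path between them. This is homotopy equivalent to the projectivized tangent bundle of $\Sigma$, and we shrink $\epsilon$ whenever convenient.

Let $\BZ^w$ be the local system of orientations of $T_x\Sigma\oplus T_y\Sigma\oplus T_{f(x)}M$. It is well defined because $\Sigma$ has even dimension and $\gamma$ compares orientations at $f(x)$ and $f(y)$. Set $A(f)=H_1(\Omega(f),\Delta;\BZ^w)$.\end{definition}

Homology of subspaces of $\Omega(f)$ always has coefficients in $\BZ^w$. Every class in $A(f)$ is a sum of loops on which $w$ is trivial and of arcs with ends in $\Delta$. A homotopy $H$ identifies each $\Omega(H_t)$ with $\Omega(H_0)$, preserving $\Delta$ and $w$.

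\begin{definition} Let $H$ be a generic homotopy between embeddings. Its \emph{double curve} is the 1-manifold of all $(t,\{x,y\})$ with $x\ne y$ and $H_t(x)=H_t(y)$. Map it to $\Omega(H_t)=\Omega(H_0)$ using the constant path. It is a transverse preimage of the diagonal of $M\times M$, so it is oriented with coefficients in $\BZ^w$. Exchanging $x$ and $y$ preserves this orientation since $\Sigma$ and $M$ have even dimension. Its noncompact ends run into $\Delta$. Let $\Dax(H)\in A(H_0)$ be its class.\end{definition}

In a generic two-parameter family the double points form a surface in the same way. Hence $\Dax(H)$ depends only on the homotopy class of $H$ rel its ends, and so is defined for all homotopies between embeddings. It vanishes on isotopies, is additive under concatenation, and is natural under codimension zero inclusions. It is unchanged by composing $H_t$ with an isotopy of $\Sigma$ or of $M$ that starts at the identity.

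\begin{remarks}\label{basic remarks} i) If $\partial\Sigma\neq\emptyset$, a loop at $R$ induces the identity of $\Omega(R)$, since it does so over a pair of points near $\partial\Sigma$. So the values of $\Dax$ on loops form a subgroup $I(R)$, and an embedding homotopic to $R$ has a well defined invariant in $A(R)/I(R)$.

ii) For $g\in\pi_1(M,R(x))$ let $s(g)\in A(R)$ be the loop in which $y$ runs around a small circle about $x$, with path class $g$. Its sign depends on local orientations at $x$, and $s(1)=0$.

iii) For a disc in an oriented manifold, the configuration space is a homotopy circle. The intersection numbers in the proof of Proposition \ref{disc} identify $A(R)$ with the subgroup of $\BZ[\pi_1(M)\setminus 1]$ fixed by inversion, and $\Dax$ with the invariant of \cite{Ga2}, \cite{KT2}. Here $s(g)$ corresponds to $g+g^{-1}$, the invariant of Gabai's self-referential disc.\end{remarks}

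\section{realization and the light bulb theorem for discs}

In this section and the next, $R:S\to X$ is an embedding with a transverse sphere $G\subset\partial X$.

\begin{proposition}\label{realization} Every element of $A(R)$ is $\Dax(H)$ for a homotopy $H$ from $R$ to an embedding.\end{proposition}

\begin{proof} By additivity it suffices to realize one loop on which $w$ is trivial, or one arc with ends in $\Delta$. For a loop based at $(x,y,\gamma)$, do a finger move along $\gamma$. For an arc, do a cusp move at each end, choosing the two signs to be opposite when compared along the arc. In both cases we obtain two double points and a path joining them in $\Omega$, along which their signs are opposite.

The underlying path of pairs is homotopic rel ends to one traced by two disjoint embedded arcs in $S$. To see this, start with two short arcs issuing from the first pair, and drag their far ends along the path by an isotopy of $S$ that fixes their near ends. The images of these arcs form a Whitney circle. It is null homotopic in $X$ because the path lies in $\Omega$.

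Span it by an immersed disc. Correct the framing by boundary twists, and push the double points of the disc off its boundary \cite{FQ}. The disc is now framed and embedded, but its interior meets the surface. The complement of the two arcs in $S$ is connected, so these intersections can be removed by tubing along it into parallel copies of $G$. This is Norman's trick \cite{No}; compare \cite{ST}. The Whitney move now gives an embedding, and the double curve of the whole homotopy is the given loop or arc.\end{proof}

\begin{proposition}\label{disc} If $S$ is a disc and $H$ is a homotopy from $R$ to an embedding $R'$ with $\Dax(H)=0$, then $R$ and $R'$ are isotopic.\end{proposition}

For orientable $X$ this is \cite[Theorem 1.1]{KT2}. We go through the argument of \cite{KT1}, \cite{KT2}, which uses a trick of Cerf, to check that orientability is not needed. It rests on the following case of Dax's theorem \cite{Da}; see \cite[\S4.1]{KT1} and \cite{Ga2} for accounts with boundary.

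\begin{theorem}[Dax]\label{dax} Consider arcs in a 4-manifold $W$ that agree with a fixed properly embedded arc near its ends. Suppose a loop of embedded arcs bounds a generic two-parameter family of maps. Each double point of the family has a sign and, ordering its preimages along the arc, an element of $\pi_1(W)$. If for each $g\neq1$ the double points with element $g$ have total sign zero, then the loop is null homotopic through embedded arcs.\end{theorem}

Dax does not assume orientability. His obstruction lies in a 0-dimensional twisted bordism group of the based loop space of $W$. The twisting is trivial on each component, because in a loop of based loops each point traces a null homotopic curve. So the signs are those computed in the universal cover.

\begin{proof}[Proof of Proposition \ref{disc}] Attach a 3-handle to $X$ along $G$ to get $W$. Then $X$ is the exterior of the cocore arc $u$, and $\pi_1(W)=\pi_1(X)$. Adding a radial strip of the handle turns $R$ and $R'$ into embeddings of a half disc $Q$, whose boundary consists of $u$ and an arc $k\subset\partial W$. It suffices to show that these are isotopic rel a neighborhood of $\partial Q$, since such an isotopy restricts to the exterior of $u$.

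Let $j_s:Q\to Q$ be a path of embeddings, equal to the identity near $k$, such that $j_0=\id$ and $j_1(Q)$ lies in a collar of $\partial Q$ on which $H$ is stationary. We can assume that this collar contains no preimage of a double point, and that outside it the arcs $j_s(u)$ are the leaves of a product foliation. The paths $R\circ j_s$ and $R'\circ j_s$ have the same endpoint. Together they join $R$ to $R'$ in the space of embeddings of $Q$ that are standard near $k$. Restriction to a collar of $u$ is a fibration, and its base is weakly equivalent to the space $\mathcal E$ of embedded arcs with a nonvanishing normal field. Our path covers a loop $\ell$ in $\mathcal E$. If $\ell$ is null homotopic, the path can be deformed into the fiber and we are done.

Forget the normal fields. Then $\ell$ bounds the family $H_t\circ j_s|u$. Its double points are the points where the double curve of $H$ meets the wall of pairs lying on a common leaf. This wall is contractible, closed and two-sided in the configuration space of the foliated region. Its preimage in $\Omega$ has one component for each $g\in\pi_1(X)$, and only the one with $g=1$ meets $\Delta$. For $g\neq 1$ the total sign in Theorem \ref{dax} is the intersection number of $\Dax(H)$ with the corresponding component, and so is zero. Therefore $\ell$ is homotopic to a loop that changes only the normal field. Such a loop is given by an integer $n\in\pi_2(S^2)$.

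A loop in $\mathcal E$ gives a 2-sphere of 2-frames in $TW$, and the orthogonal plane bundle has an Euler number. For the loop $n$ it is $\pm2n$. For $\ell$ it is, up to sign, the difference of the normal Euler numbers of $R$ and $R'$ relative to a common framing of the boundary. The lifts of these discs to the universal cover are embedded and homotopic, so each Euler number is the same homological self intersection number. Hence $n=0$.\end{proof}

\section{Proof of Theorem \ref{main}}

Let $H$ be a homotopy from $R$ to $R'$ with $\Dax(H)=0$. We show that $R$ and $R'$ are isotopic. The rest of the first paragraph of the theorem then follows from additivity and Proposition \ref{realization}. The second paragraph is the case $X=M\setminus\nu(G)$.

Choose disjoint properly embedded arcs $a_1,\dots,a_m$ that cut $S$ into a disc and miss $G$, and let $a$ be their union. Write
$$\Omega(R)=\Omega=\Omega_0\cup\Omega_1\cup\Omega_2,$$
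where $\Omega_i$ consists of the triples with exactly $i$ points on $a$. The set $\Omega_2$ is a closed submanifold of codimension two. The set $\Omega_1$ is a closed hypersurface in $\Omega'=\Omega_0\cup\Omega_1$. The components of both are contractible, since they cover contractible sets of pairs. Let $\Delta_0\subset\Delta$ consist of the pairs whose short path misses $a$.

Call a generic homotopy \emph{clean} if every stage is an embedding near $a$. By general position a one-parameter family has no singular point on $a$ and no double point with both preimages on $a$. So we can assume that $H$ is clean. The double curve of a clean homotopy defines a class $d(H)\in H_1(\Omega',\Delta_0)$, which is additive and maps to $\Dax(H)$.

\step{1} We can assume that $d(H)=0$.
\vskip 8pt

\noindent\emph{Proof.} We may precede $H$ by any clean loop at $R$. So it suffices to realize, by such loops, generators for the kernels of the two maps
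$$H_1(\Omega',\Delta_0)\to H_1(\Omega,\Delta_0)\to H_1(\Omega,\Delta).$$

The second kernel is the image of $H_1(\Delta,\Delta_0)$. This is generated by paths in $\Delta$ that cross one $a_i$ once. To realize such a path, create a small kink beside $a_i$ by a cusp move, slide it across $a_i$, and remove it by a cusp move on the other side.

The first kernel is generated by linking circles of the components of $\Omega_2$. Pick a point $(x,y,\gamma)$ in a given component. Push a small disc about $x$ along $\gamma$ until $x$ lands on $R(y)$, creating no other double point of $a$. Then vary the tip of this finger in the two directions normal to both branches of $a$. This gives a two-parameter family of immersions whose double surface meets $\Omega_2$ exactly once, transversely, in the given component. Now form the loop that pushes the finger nearly to $R(y)$, runs around the boundary of the family, and retracts the finger. It is clean, and its double curve is homologous in $\Omega'$ to the linking circle, up to sign. \qed

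\step{2} We can assume in addition that $H$ is stationary on a neighborhood of $a$, and maps the rest of $S$ into the exterior of $R(a)$.
\vskip 8pt

\noindent\emph{Proof.} On thin bands about $a$ the homotopy is an isotopy. Extend it to an ambient isotopy $\Phi_t$ and replace $H_t$ by $\Phi_t^{-1}H_t$. This changes $R'$ by an isotopy, does not change $d(H)$, and makes $H$ stationary on the bands. Let $X_1=X\setminus\nu(R(a))$, with the neighborhood so thin that $R$ and $R'$ meet it in the same still thinner bands. Let $D\subset S$ be the disc complementary to those bands.

By general position $\pi_1(X_1)=\pi_1(X)$ and the pair $(X,X_1)$ is 2-connected. By the relative Hurewicz theorem, a class in $\pi_3(X,X_1)$ is determined by its intersection numbers with the lifts of the arcs $R(a_i)$ to the universal cover. The map $H|D\times I$ represents such a class. Its intersections with the arcs are exactly the crossings of the double curve with $\Omega_1$, and the lifts of the arcs correspond to the components of $\Omega_1$. So its intersection numbers are, up to sign, those of $d(H)$ with these components, and they vanish. Hence $H|D\times I$ can be deformed rel boundary into $X_1$.

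The deformation is stationary on the bands. Its double surface therefore misses $\Omega_2$ and approaches the diagonal only in $\Delta_0$. Thus $d(H)$ is still zero. \qed

\step{3} $R$ and $R'$ are isotopic.
\vskip 8pt

\noindent\emph{Proof.} Now $H|D$ is a homotopy between discs in $X_1$, and $G\subset\partial X_1$ is a transverse sphere for them. Since $\pi_1(X_1)=\pi_1(X)$, we have $A(R|D)=H_1(\Omega_0,\Delta_0)$, and $\Dax(H|D)$ maps to $d(H)=0$ in $H_1(\Omega',\Delta_0)$. The kernel of this map is the image of $H_2(\Omega',\Omega_0)$. By the Thom isomorphism that group is $H_1(\Omega_1)=0$. Therefore $\Dax(H|D)=0$. By Proposition \ref{disc} the two discs are isotopic in $X_1$ rel boundary. \qed

\section{isotopies that move the transverse sphere}

In this section $R:\Sigma\to M$ has a transverse sphere $G$ in the interior of $M$, and $z=R^{-1}(G)$. We put $X=M\setminus\nu(G)$ and $S=R^{-1}(X)$, and write $R_S$ for the restriction $S\to X$. Call a loop of ordered triples \emph{inessential} if each of its two points traverses a curve that preserves orientation in the surface and is null homotopic in the 4-manifold. These loops generate $N(R)$.

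We first make a homotopy stationary near $z$, and then show how to remove its other intersections with $G$.

\begin{lemma}\label{near G} Let $H$ be a homotopy from $R$ to an embedding $R'$ with the same transverse sphere. After following $H$ by an isotopy through such embeddings, it can be deformed rel ends to be stationary near $z$. If the images of $R$ and $R'$ coincide near $G$, the isotopy can be taken to be a reparametrization.\end{lemma}

\begin{proof} Make $H$ transverse to $G$. Then $H^{-1}(G)$ has exactly one arc component, and it joins the two ends of $\Sigma\times I$. Reparametrize by an isotopy of $\Sigma$ so that this arc is homotopic rel ends to $z\times I$. Its normal bundle is pulled back from that of $G$, so $R$ and $R'$ now cross $G$ with the same sign. We can therefore isotope $R'$ near $G$ to agree with $R$ on a disc about $z$. If the images coincide there, a reparametrization does this. The track of $z$ is now homotopic to a loop in $G$, hence is null homotopic, and the lemma follows.\end{proof}

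Suppose that two embedded spheres in $M$ meet once, transversely, and that one has trivial normal bundle. A closed regular neighborhood $U$ of their union is simply connected and has boundary $S^3$. If $H$ is generic and $U$ is thin, then $T=H^{-1}(U)$ is a tubular neighborhood of a 1-manifold in $\Sigma\times I$. Its components are balls and orientable solid tori, since normal bundles of spheres are orientable. As $S^3$ is 2-connected, we can redefine $H$ on any of these solid tori to map it into a collar of $\partial U$, away from both spheres.

\begin{lemma}\label{locality} If $H'$ is obtained from $H$ in this way, then $\Dax(H')-\Dax(H)\in N(R)$.\end{lemma}

\begin{proof} Let $\Omega_T$ be the space of unordered pairs of points of $T$ with distinct projections to $\Sigma$. Joining their images by a path in $U$ defines a map $\Omega_T\to\Omega(R)$. It is the same map for $H$ and $H'$ because $U$ is simply connected, and $w$ pulls back trivially. The two double curves agree outside $U$. Their difference is therefore a sum of loops in $\Omega_T$ and of arcs that end near the diagonal of $T$.

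If the two points lie in different components of $T$, such a loop lifts to a loop of ordered pairs. In a single component of $T$, the pairs near the diagonal form a connected set that maps to $\Delta$ and contains a loop exchanging the two points. So modulo $\Delta$ each of our loops and arcs can be replaced by a loop of ordered pairs. Both points of such a loop traverse curves in $T$. These preserve orientation and map into $U$, so the loop is inessential.\end{proof}

Next we construct loops at $R_S$. Let $C\subset S$ be a collar of the boundary circle about $z$. We choose it so that $X$ has a collar $G\times C$ in which each sphere $G_y=G\times y$ meets the surface only at $R(y)$.

\begin{lemma}\label{bubble} Let $\lambda=(x_\theta,y_\theta,\gamma_\theta)$ be a loop of ordered triples in $\Omega(R_S)$ with $y_\theta\in C$ and $x_\theta\notin C$, such that the curve $x_\theta$ preserves orientation. Then $\lambda\in I(R_S)$.\end{lemma}

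\begin{proof} After a small homotopy of $\lambda$, choose $t_\theta$ so that $(x_\theta,t_\theta)$ is an embedded circle in the interior of $S\times I$. It has a product neighborhood $S^1\times D^2$ of small radius $r$. Choose a loop of paths $p_\theta$ from $R(x_\theta)$ to $G_{y_\theta}$ in the classes $\gamma_\theta$. We can take each $p_\theta$ to be embedded and to meet $G\times C$ only in a final radial segment, so that it meets $G_{y_\theta}$ only at its endpoint. Subject to this, choose everything generically.

Alter the constant homotopy on each disc $\theta\times D^2$ as follows. Stretch an outer annulus over the former image of the whole disc. Collapse a middle annulus onto $p_\theta$, and wrap the inner disc once over $G_{y_\theta}$. Let $J$ be a small generic perturbation of the resulting loop at $R_S$.

As $r$ and the perturbation tend to zero, the double points of $J$ outside $\Delta$ accumulate only on triples of three kinds. The first come from $G_{y_\theta}\cap R(S)$ and form $\lambda$. The second come from intersections of $p_\theta$ with $R(S)$. The third come from intersections of $p_\theta\cup G_{y_\theta}$ with $p_{\theta'}\cup G_{y_{\theta'}}$, where $\theta\neq\theta'$ and $t_\theta=t_{\theta'}$. By general position there are only finitely many triples of the second and third kinds outside $\Delta$, and each consists of two distinct points of $S$. Double curves confined to contractible neighborhoods of these contribute nothing. Each $G_{y_\theta}$ crosses $R(S)$ once, transversely. Hence $\Dax(J)=\pm\lambda$.\end{proof}

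\begin{lemma}\label{reduced} If the meridian of $G$ is null homotopic in $X$, then $N(R_S)\subset I(R_S)$ and $A(R_S)/N(R_S)\cong A(R)/N(R)$.\end{lemma}

\begin{proof} The core of $C$ is a meridian of $G$. So there is a loop in $\Omega(R_S)$ in which one point runs parallel to this core while the other stays fixed, with any given path class. Whichever of the two points is nearer the boundary, the loop lies in $I(R_S)$ by Lemma \ref{bubble}. The difference of the two versions is $\pm s(g)$, with $g$ arbitrary. Thus every $s(g)$ lies in $I(R_S)$.

Now take any inessential loop, and allow the two points to collide during homotopies. The loop can then be deformed to a sum of two loops, in each of which one point moves outside $C$ and the other stays fixed in $C$. These lie in $I(R_S)$ by Lemma \ref{bubble}. Each collision changes the class by some $\pm s(g)$. This proves the first assertion.

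Since $\pi_1(X)=\pi_1(M)$, the pair $(\Omega(R_S),\Delta)$ is obtained, up to homotopy, from $(\Omega(R),\Delta)$ by deleting the codimension two set where one point is $z$. So $A(R_S)\to A(R)$ is onto, and its kernel is generated by linking circles of that set. These are inessential in $X$. Also, an inessential loop in $\Omega(R)$ can be pushed off that set, and is then inessential in $X$. The second assertion follows.\end{proof}

\begin{proof}[Proof of Theorem \ref{free}] An isotopy has $\Dax=0$. Conversely, suppose that $\Dax(H)\in N(R)$. By Lemma \ref{near G} we can assume that $H$ is stationary near $z$.

A null homotopy of the meridian gives an immersed sphere that meets $G$ once. Tubing its double points into parallel copies of $G$ makes it embedded. Apply Lemma \ref{locality} to this sphere and $G$, redefining $H$ near every closed component of $H^{-1}(G)$. The new homotopy $H'$ meets $G$ only along $z\times I$, and $\Dax(H')\in N(R)$. By Lemma \ref{reduced}, its invariant in $A(R_S)$ lies in $I(R_S)$. Theorem \ref{main} now gives an isotopy fixing a neighborhood of $G$. The statement about images follows from the last sentence of Lemma \ref{near G}. Realization follows from Proposition \ref{realization} and Lemma \ref{reduced}.

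Finally let $\Sigma$ be orientable. The space $\Omega(R)$ is the quotient by $\pi_1(M)$ of the space of unordered pairs of points on lifts of $R$ that have distinct images in $\Sigma$. Its components correspond to the orbits of pairs $\{C,C'\}$ of lifts, where $C=C'$ is allowed.

If $C\neq C'$, the component is the quotient, by a free action of $\Stab\{C,C'\}$, of $C\times C'$ minus a set of codimension two. The loops that lift to this connected cover are exactly the inessential ones, and $w$ descends to $w_1(M)$ on the stabilizer. The five term exact sequence in group homology gives the stated summand. If $C=C'$, the corresponding covering group is $\Stab(C)\times\BZ_2$, and $\pi_1(\Delta)$ maps onto it. So modulo $\Delta$ every cycle is a sum of inessential loops, and this component contributes nothing.\end{proof}

\section{a second obstruction}

In this section we prove Theorem \ref{counterexample}. The new obstruction combines the Dax invariant with the second homology class swept out by the double point loops. Such classes are part of the bordism invariants of \cite{Da} and \cite{HQ}, and our construction is similar in spirit to Stong's secondary invariant \cite{St}.

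Plumb two copies of $S^2\times D^2$ together twice, with opposite signs, to get an oriented manifold $M_0\simeq S^1\vee S^2\vee S^2$. Call the core spheres $G$ and $B$. For suitable lifts their equivariant intersection number is $1-h$, where $h$ generates $\pi_1(M_0)$. Join a fiber over $G$ to a fiber over $B$ by a band in $\partial M_0$, and push the band inside to get a disc $D$. Both $G$ and $B$ are transverse spheres for $D$. Let $V$ be another fiber over $B$, disjoint from $D$ and $G$.

For use in the closed case, let $M$ be $M_0$ with any number of orientable 1-handles attached. Let $v:\pi_1(M)\to\BZ_2$ send $h$ to $1$ and the new generators to $0$. Since $\pi_1(M)$ is free, $A(D)$ is free abelian on the classes $s(g)=s(g^{-1})$, $g\neq1$.

\begin{definition} Let $H$ be a generic homotopy from $D$ to an embedding. Define $\Psi_1(H)\in\BZ_2$ to be the image of $\Dax(H)$ under $s(g)\mapsto v(g)$.

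Let $\delta\subset D\times I$ be the closure of the set of preimages of double points. It is a closed 1-manifold, and $H(\delta)=0$ as a mod 2 chain, since each double point has two preimages. Let $F$ be the mod 2 chain swept out by moving $\delta$ vertically down to $D\times0$. Then $H(F)$ is a cycle relative to $D$. Define $\Psi_2(H)\in\BZ_2$ to be its intersection number with $V$.\end{definition}

For a generic two-parameter family the preimages of double points form a surface, whose image is again zero mod 2. The 3-chain below it shows that $\Psi_2(H)$ depends only on the homotopy class of $H$ rel its ends. Following $H$ by an isotopy changes neither $\Psi_1$ nor $\Psi_2$. For a loop at $D$, the number $\Psi_2(H)$ is the mod 2 linking number of $\delta$ with $H^{-1}(V)$. So $\Psi_1$ and $\Psi_2$ are homomorphisms on the group of homotopy classes of loops at $D$, which is $\pi_3(M)$.

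\begin{lemma}\label{agree} $\Psi_1=\Psi_2$ on $\pi_3(M)$.\end{lemma}

\begin{proof} The universal cover of $M$ is homotopy equivalent to the wedge of the lifts of $B$ and $G$. So $\pi_3(M)$ is generated by the Hopf classes $Q\circ\eta$ and the Whitehead products $[Q,Q']$ of such lifts. We show that both homomorphisms are $1$ on the product of a lift of $B$ with a lift of $G$, and $0$ on the other generators.

\step{1} The values of $\Psi_1$.
\vskip 8pt

By the formula in \cite[\S1.1]{KT2}, if $Q$ and $Q'$ have equivariant intersection number $\sum n_gg$, then $\Dax([Q,Q'])=\pm\sum n_gs(g)$. For lifts of the same sphere this is zero. Since $2(Q\circ\eta)=\pm[Q,Q]$ and $A(D)$ is torsion free, $\Dax(Q\circ\eta)=0$ as well. For a lift of $B$ and a lift of $G$, the intersection number has two terms, and $v$ takes different values on them. So $\Psi_1=1$ there.

\step{2} The values of $\Psi_2$.
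\vskip 8pt

Attach 2-handles to $M$, away from $D$ and $V$, along free generators of $\pi_1(M)$. The result is a manifold $M^+\simeq S^2\vee S^2$, and $\Psi_2$ can be computed there. The group $\pi_3(M^+)$ is generated by $B\circ\eta$, $G\circ\eta$ and $[B,G]$. For $Q=B$ or $G$, the disc $D$ meets a neighborhood $Q\times D^2$ in a fiber. The class $Q\circ\eta$ is represented by a loop of graphs of maps $D^2\to Q$. These are embeddings, so $\Psi_2(Q\circ\eta)=0$, and hence $\Psi_2([Q,Q])=0$. It remains to show that $\Psi_2([B,G])=1$. For this it suffices to find any loop $J$ with $\Psi_2(J)=1$.

Take adjacent, oppositely oriented parallel copies $G^+$ and $G^-$ of $G$, and join each to $D$ by a thin tube, the two tubes being parallel. The resulting immersed disc has the two double points $G^\pm\cap D$. It is obtained from $D$ by one finger move, away from $V$, by pushing across the ball between $G^+$ and $G^-$. Let $J$ consist of this finger move, then a spin of the arc guiding the tube to $G^+$ once around $B$, and then the inverse of the finger move.

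The arc crosses $V$ an odd number of times. Each crossing contributes to $J^{-1}(V)$ a circle that goes around the tube and is confined to a short time interval. At other moments the arc crosses $D$ or $G^\pm$. The resulting components of $\delta$ lie in other short time intervals, so they do not link $J^{-1}(V)$. What remains of $\delta$ is the preimage of the two persistent double points. During the spin, exactly one of its four strands lies in the subdisc bounded by the tube to $G^+$. So it links each circle of $J^{-1}(V)$ once, and $\Psi_2(J)=1$.\end{proof}

\begin{proof}[Proof of Theorem \ref{counterexample}] Apply Proposition \ref{realization} in $M_0\setminus(\nu(G)\cup\nu(V))$. It gives a disc $D'$ with transverse sphere $G$, and a homotopy $H$ from $D$ to $D'$ that misses $V$ and has $\Dax(H)=s(h)$ in $M_0$. Thus $\Psi_1(H)=1$ and $\Psi_2(H)=0$. If $D'$ were isotopic to $D$, following $H$ by the isotopy would give a loop that contradicts Lemma \ref{agree}. On the other hand $\Dax([B,G])=\pm s(h)$ for suitable lifts. Preceding $H$ by this loop or its inverse gives a homotopy from $D$ to $D'$ with vanishing Dax invariant.

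For the closed case, let $\Sigma_0$ be an orientable surface of genus at least two with one boundary circle. Glue $\Sigma_0\times D^2$ to $M_0$ along a neighborhood of $\partial D$, and call the result $\hat M$. Capping $D$ and $D'$ with $\Sigma_0$ gives closed surfaces $R,R':\Sigma\to\hat M$. They have transverse sphere $G$ and are joined by a homotopy with vanishing Dax invariant. Note that $\hat M\simeq\Sigma\vee S^1\vee S^2\vee S^2$.

The definition of $\Psi_2$ and the proof of its invariance apply unchanged to homotopies starting at $R$. To extend $\Psi_1$, let $v$ send $h$ to $1$ and $\pi_1(\Sigma)$ to $0$, and consider a component of $\Omega(R)$ whose paths have $v=1$. It corresponds to a pair of distinct lifts. Their stabilizer is trivial, since $\pi_1(\Sigma)$ is a free factor of the torsion free group $\pi_1(\hat M)$. So the component is $\mathbb R^4$ minus a locally finite family of disjoint planes, and its first homology is free on classes $s(g)$. Let $\Psi_1$ be the mod 2 sum of all these coefficients.

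The centralizer of $\pi_1(\Sigma)$ in $\pi_1(\hat M)$ is trivial. Also $H^1(\Sigma;\pi_2(\hat M))=0$, because $\pi_2(\hat M)$ is a free $\BZ[\pi_1(\Sigma)]$-module and $H^1_c(\mathbb R^2)=0$. By obstruction theory every loop at $R$ can be deformed to one supported in $D$, given by an element of $\pi_3(\hat M)$. Add to $M_0$ some 1-handles in $\hat M$ that miss $\Sigma_0$ and carry generators of $\pi_1(\Sigma)$. The resulting submanifold $M$ carries $\pi_1(\hat M)$ and $\pi_2(\hat M)$, and hence $\pi_3(\hat M)$. By Lemma \ref{agree}, $\Psi_1=\Psi_2$ on every loop at $R$. As before, $R$ and $R'$ are not isotopic.\end{proof}

\section{applications and questions}\label{applications}

\begin{proof}[Proof of Corollary \ref{homotopy implies isotopy}] We check that the direct sum in Theorem \ref{free} is zero. In case i) there is only one lift. In case ii) an element that preserves each of two distinct lifts is trivial, by malnormality. So an element that exchanges them has trivial square, and is excluded. In case iii) each stabilizer is trivial or is generated by an orientation reversing element of order two, and $H_1(\BZ_2;\BZ^w)=0$ for nontrivial $w$.\end{proof}

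\begin{remark} For a sphere the condition on the meridian is automatic, and $A(R)/N(R)$ is the $\BZ_2$-vector space on the orientation preserving elements of order two. For orientable $M$ this is the group that appears in \cite{ST}.\end{remark}

\begin{proof}[Proof of Theorem \ref{stable}] Stabilization changes neither $\Omega(R)$ nor $N(R)$. Assume i). We can suppose that $H$ misses the ball used to form the connected sum. Tube the transverse sphere to $S^2\times\mathrm{pt}$, away from both surfaces; compare \cite{AKMRS}. The result is a common transverse sphere that meets $\mathrm{pt}\times S^2$ once, so its meridian is null homotopic in its complement. Theorem \ref{free} gives ii), and ii) implies iii).

Assume iii), and apply Lemma \ref{locality} to the two spheres of one summand, starting with the isotopy. The surfaces miss these spheres, so all components of $T$ are solid tori. We obtain a homotopy with invariant in $N(R)$ that misses both spheres, and so lies in $M\#(k-1)(\stwostwo)$ minus a point. Repeating this for each summand gives i).\end{proof}

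\begin{proof}[Proof of Theorem \ref{bundles}] Let $p:M\to\Sigma$ be the projection, and use the notation of \S5. Then $p$ identifies $\pi_1(M)$ with $\pi_1(\Sigma)$ and $\pi_1(X)$ with $\pi_1(S)$.

\step{1} The invariant is well defined, and each embedding $R'$ in question is isotopic to one that is homotopic to $R$ away from $G$.
\vskip 8pt

The identity component of the diffeomorphism group of $\Sigma$ is homotopy equivalent to that of its space of self maps \cite{EE}. By homotopy lifting, any loop at $R$ can be deformed to the form $\sigma_t\circ\psi_t$, with $\sigma_t$ sections and $\psi_t$ diffeomorphisms. Such a loop has no double points, and its action on $\Omega(R)$ is isotopic to the identity. So $\Dax(H)$ depends only on the ends of $H$.

The map $p\circ R'$ has a single, regular preimage of $z$. Thus it is onto, and hence an isomorphism, on fundamental groups of the punctured surfaces. By Nielsen's theorem it is homotopic to a diffeomorphism, away from that preimage. Lifting, we find that $R'$ is homotopic away from $G$ to a reparametrized section. As above, the homotopy from $R$ to this map can be deformed to the form $\sigma_t\circ\psi_t$. Reparametrize to remove $\psi_t$, and use a fiber preserving isotopy to make $\sigma_t$ stationary near $z$.

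\step{2} Computation of $A(R)$ and $A(R_S)$.
\vskip 8pt

Enlarge $\Omega(R)$ by the codimension two submanifold $\Lambda$ of triples $(x,x,g)$ with $g\ne1$. The result is the space of unordered pairs of distinct points in the universal cover of $\Sigma$, modulo $\pi_1(\Sigma)$. Moving the two points toward their midpoint, in a hyperbolic or flat metric, deforms it into $\Delta$. By the Thom isomorphism $A(R)$ is a twisted zeroth homology group of $\Lambda$. It has one cyclic summand, generated by $s(g)$, for each nontrivial conjugacy class up to inversion. The same holds for $A(R_S)$, with $\pi_1(S)$ in place of $\pi_1(\Sigma)$.

Hence $A(R_S)\to A(R)$ is onto, and every value occurs by Proposition \ref{realization}. The kernel is generated by the differences $s(g')-s(g)$, where $g'$ is obtained from the loop $g$ in $S$ by pushing one strand across $z$.

\step{3} Injectivity.
\vskip 8pt

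By Step 1 and Theorem \ref{main}, it suffices to show that changing the invariant in $A(R_S)$ by such a difference preserves the isotopy class in $M$. Let $R'$ agree with $R$ near $G$. Let $G'$ be the fiber over a point $z'$ very close to $z$, so that $G'$ is also a transverse sphere for $R'$. The loops $g$ and $g'$ pass on opposite sides of the pair $\{z,z'\}$. Let $g''$ pass between the two points, so that it is homotopic to $g'$ in $\Sigma\setminus z$ and to $g$ in $\Sigma\setminus z'$. (Exchange the names of $g$ and $g'$ if necessary.) Realize $s(g'')-s(g)$ in the exterior of $G\cup G'$ by a homotopy from $R'$ to some $R''$. In the exterior of $G$ its invariant is $s(g')-s(g)$. In the exterior of $G'$ its invariant is zero, so $R''$ is isotopic to $R'$ by Theorem \ref{main}.\end{proof}

\begin{proof}[Proof of Theorem \ref{planes}] Let $t$ generate $\pi_1(M)$, and let $P$ and $G$ be the two factor spheres of $\stwostwo$. They form a basis of $\pi_2(M)$ over $\BZ[t^{\pm1}]$. Put $\beta=(t-t^{-1})G$. The class $P+2\beta$ has vanishing Wall self intersection number. By \cite[Theorem 1.1]{ST} it is represented by an embedded sphere $P'$ with transverse sphere $G$, and we can assume that $P'=P$ near $G$.

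Let $R$ and $R'$ be the connected sums of $P$ and $P'$ with the same standard projective plane in a small ball. They carry no essential loop of $M\setminus G$. Their normal Euler numbers agree, since $P$ and $P'$ are homologous in $M$. They are homotopic, because maps of $\rptwo$ to the universal cover $\tilde M$ are classified by $H^2(\rptwo;\pi_2(M))=\pi_2(M)/2\pi_2(M)$.

Let $\tilde R$ and $\tilde R'$ be the lifts in the mod 2 class of $P$. Let $E$ be a disc in the small ball spanning the core of the crosscap of $\tilde R$, oriented so that $2E=P$ in $H_2(\tilde M,\tilde R)$. This group is an extension of $\BZ_2$ by the free abelian group $H_2(\tilde M)$. It is torsion free, because $P$ is not divisible by two in $H_2(\tilde M)$. In the same way $H_2(\tilde M,\tilde R')$ is torsion free, and contains a local disc $E'$ with $2E'=P+2\beta$.

Suppose an ambient isotopy carries $R$ to $R'$. Its lift ends in a diffeomorphism $\varphi$ that commutes with $t$, acts trivially on $H_2(\tilde M)$, and so takes $\tilde R$ to $\tilde R'$. Then $2\varphi(E)=P=2(E'-\beta)$, whence $\varphi(E)=E'-\beta$. Now take mod 2 intersection numbers with the next lift. Since $E$ misses $t\tilde R$, we have $\varphi(E)\cdot t\tilde R'=0$. But $E'\cdot t\tilde R'=0$ and $\beta\cdot t\tilde R'=1$, a contradiction.\end{proof}

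The first question below is the simplest case that our methods leave open. It is a form of Gabai's question in \cite[\S10]{Ga1} about surfaces that are inessential in $M$ but not in $M\setminus G$. By Theorems \ref{free} and \ref{stable} the answer is yes if $M\setminus G$ is simply connected, and is always yes after one stabilization.

\begin{question} Let $M$ be simply connected. Are homotopic orientable surfaces with a common transverse sphere isotopic?\end{question}

\begin{question} Replace homotopy classes of paths by actual paths in the definition of $\Omega(R)$, and record the normal bordism class of the double curve. Is this a complete obstruction to isotopy for surfaces with an arbitrary common transverse sphere?\end{question}

\end{document}
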